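\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exa}[equation]{Example}
\newtheorem{set}[equation]{Setup}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb C\mathbb P^2}
\newcommand{\RP}{\mathbb R\mathbb P^2}
\newcommand{\conj}{\mathrm{conj}}
\DeclareMathOperator{\Int}{int}

\begin{document}
\title{Infinitely many real symplectic plane curves of the same degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Non-singular real algebraic plane curves of a given degree form finitely many rigid isotopy classes. We prove that the symplectic analogue of this fact is false. In every composite degree $m\geq 12$ other than $15$ and $25$, there are infinitely many smooth conjugation-invariant symplectic surfaces $C\subset\CP$ for which the triples $(\CP,\RP,C)$ are pairwise non-homeomorphic. All of them have the real part and the complex orientations of one algebraic curve. In every degree $m\geq 20$ divisible by $4$, we also construct an infinite family of maximal curves. Hence the real symplectic isotopy problem has a negative answer for maximal curves.

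\medskip\noindent
R\'ESUM\'E. Pour tout entier compos\'e $m\geq 12$ distinct de $15$ et $25$, nous construisons une infinit\'e de courbes symplectiques r\'eelles lisses de degr\'e $m$ dans $\CP$, de m\^eme partie r\'eelle et deux \`a deux topologiquement distinctes. Pour tout $m\geq 20$ divisible par $4$, nous construisons une telle famille de courbes maximales.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Equip $\CP$ with the Fubini--Study form and with the complex conjugation $\conj$. A \textit{real symplectic curve} is a smooth closed connected symplectic surface $C\subset\CP$ invariant under $\conj$. These are the non-singular \textit{real pseudoholomorphic curves} of \cite{Ore21}. The \textit{degree} of $C$ is the integer $m$ such that $C$ is homologous to $m$ times a line, and the \textit{real part} of $C$ is $\R C=C\cap\RP$.

As for an algebraic curve, the genus of $C$ is $g=\frac{(m-1)(m-2)}{2}$, and $\R C$ consists of at most $g+1$ circles. The curve is \textit{maximal} if there are exactly $g+1$ of them. It is \textit{separating} if $C\setminus\R C$ has two connected components; their closures are the \textit{halves} of $C$, and they induce the two \textit{complex orientations} of $\R C$. Maximal curves are separating.

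\begin{defn}\label{defn: equivalent}
Two real symplectic curves $C$ and $C'$ are \textit{topologically equivalent} if some homeomorphism of $\CP$ preserves $\RP$ and sends $C$ to $C'$.
\end{defn}

The homeomorphism need not commute with $\conj$. Curves joined by a smooth isotopy of $\conj$-invariant surfaces, symplectic or not, are topologically equivalent. The complement of the real discriminant has finitely many connected components, so algebraic curves of degree $m$ form finitely many equivalence classes. In this paper, we show that this finiteness does not extend to real symplectic curves.

\subsection{Organisation of the paper}
In Section \ref{subsec: degree}, we give the form of our results which involves only the degree (Proposition \ref{prop: degree}). Section \ref{subsec: known} reviews earlier work, and Section \ref{subsec: nonalg} draws the consequence for the real symplectic isotopy problem. The main results, Theorems \ref{thm: main} and \ref{thm: max}, are stated in Section \ref{subsec: statement} and proved in Section \ref{subsec: proof}. Both start from an auxiliary algebraic curve. Such curves are constructed in Section \ref{subsec: exa}, which also contains an example and an application.

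\subsection{Curves of a fixed degree}\label{subsec: degree}

\begin{prop}[Particular case of Theorems \ref{thm: main} and \ref{thm: max}]\label{prop: degree}
\leavevmode
\begin{enumerate}
\item Let $m\geq 12$ be a composite integer different from $15$ and $25$. There exist a non-singular separating real algebraic curve $C$ of degree $m$ and infinitely many separating real symplectic curves of degree $m$, pairwise topologically inequivalent, which coincide with $C$ near $\RP$ and have the same complex orientations as $C$.
\item Let $m\geq 20$ be divisible by $4$. There exist infinitely many maximal real symplectic curves of degree $m$, pairwise topologically inequivalent, which coincide near $\RP$ and have the same complex orientations.
\end{enumerate}
\end{prop}

\subsection{Generalities on symplectic isotopy}\label{subsec: known}
The symplectic isotopy problem asks whether every smooth symplectic surface in $\CP$ is symplectically isotopic to an algebraic curve. Gromov \cite{Gro85} proved this in degrees $1$ and $2$, and Siebert and Tian \cite{ST05} up to degree $17$. Infinite families of inequivalent surfaces are known when one of the hypotheses is dropped. Moishezon \cite{Moi94} found such families among plane curves with nodes and cusps, and Auroux, Donaldson and Katzarkov \cite{ADK03} explained them by braiding along a Lagrangian annulus. Fintushel and Stern \cite{FS99} used braids to obtain symplectic tori in other $4$-manifolds. Finashin \cite{Fin02} knotted plane algebraic curves in the smooth category.

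The real version of the problem asks for an isotopy through real symplectic curves. Differences between the real algebraic and the real symplectic categories are known for curves on ruled surfaces \cite{Wel02} and for reducible plane curves; see \cite{OS02}, \cite{Ore26} and the survey in \cite[\S2]{Ore21}. The closest result to ours is due to Orevkov.

\begin{thm}[{\cite[Theorem 1.1 and Proposition 1.5]{Ore21}}]\label{thm: orevkov}
In every degree $m\equiv 9 \pmod{12}$, there is a separating real symplectic curve whose real part, endowed with a complex orientation, is not isotopic to that of any non-singular separating real algebraic curve of degree $m$.
\end{thm}

Theorem \ref{thm: orevkov} leaves two questions which, to our knowledge, have not been answered. The first is whether the number of classes of real symplectic curves of a given degree is finite. The oriented real part cannot decide this, since it has only finitely many isotopy types in each degree. The second is whether every maximal real symplectic curve is equivariantly isotopic to an algebraic one. Maximal curves are the subject of Hilbert's sixteenth problem, and the curves constructed in \cite{Ore21} are not maximal.

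We modify curves by an equivariant form of the braiding of \cite{ADK03}. For a half-twist of two strands, this is the \textit{swapping of parallel ovals} of \cite[\S6]{Ore21}, where it serves to change complex orientations. We use pure braids on at least four strands, which leave the complex orientations unchanged. Their effect is detected by homological relations in branched coverings. These coverings, and bounds on the number of such relations, underlie the inequalities of Arnold and of Viro--Zvonilov \cite{Arn71, Wil78, VZ93}. What is new here is that the coefficients of a relation can be unbounded in a fixed degree.

\subsection{Curves which are not isotopic to algebraic ones}\label{subsec: nonalg}
In each family of Proposition \ref{prop: degree}, only finitely many curves can be equivalent to algebraic ones. This answers the second question as well.

\begin{cor}\label{cor: nonalg}
In every degree $m\geq 20$ divisible by $4$, infinitely many topological equivalence classes of maximal real symplectic curves contain no real algebraic curve. The same holds for separating curves in every degree listed in $(1)$ of Proposition \ref{prop: degree}.
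\end{cor}

\subsection{Statement of the main results}\label{subsec: statement}
We first define the invariants. Let $p$ be a prime and let $C$ be a real symplectic curve of degree $pn$. The group $H_1(\CP\setminus C;\Z)\simeq\Z/pn$ is generated by a meridian of $C$. Hence there is a unique cyclic covering
$$\pi:Y\rightarrow\CP$$
of degree $p$ branched along $C$. Let $t$ be the deck transformation given by the meridian, and set $\zeta=e^{2\pi i/p}$.

If $p$ is odd, set $R=\RP$. If $p=2$, then $\R C$ is the common boundary of two complementary subsurfaces of $\RP$, exactly one of which is orientable. In this case, let $R$ be the orientable one if $n$ is even, and the other one if $n$ is odd. Set $\widetilde R=\pi^{-1}(R)$. For $p=2$, this is a closed surface, namely the fixed set of one of the two involutions of $Y$ which lift $\conj$. In general it is a $2$-dimensional complex. A class in $H_2(\widetilde R;\C)$ has a \textit{multiplicity}, defined up to sign, on each connected component of $\pi^{-1}(R\setminus\R C)$.

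\begin{defn}\label{defn: invariants}
\leavevmode
\begin{enumerate}
\item A \textit{relation} is a non-zero class $v\in H_2(\widetilde R;\C)$ which satisfies $t_*v=\zeta v$ and maps to zero in $H_2(Y;\C)$. If $C$ is separating and has a relation, then $\mu_p(C)$ is the ratio between the largest and the smallest absolute value of the non-zero multiplicities of this relation.
\item For $p=2$, the group $G(C)$ is the quotient of $H_2(Y;\Z)$ by the classes of those connected components of $\widetilde R$ which are tori.
\end{enumerate}
\end{defn}

We show in Lemma \ref{lem: unique} that a separating curve has at most one relation up to a scalar, so $\mu_p(C)$ is well defined. A topological equivalence preserves $R$, lifts to the coverings and conjugates $t$ to $t^{\pm1}$. Conjugating the coefficients exchanges the eigenvalues $\zeta$ and $\zeta^{-1}$ and preserves absolute values. Therefore $\mu_p(C)$ and the isomorphism class of $G(C)$ are invariant under topological equivalence.

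Next, let $B=\{b=0\}$ be a non-singular real cubic whose real part consists of an oval $O$ and a pseudoline $J$. Take an affine chart containing $O$, with the origin inside $O$. By B\'ezout's theorem, real lines through the origin are transverse to $O$. So the polar angle $x$ and the function $y=b$ extend to holomorphic coordinates near $O$, in which $\conj(x,y)=(\bar x,\bar y)$. For small $\tau_0,r_0>0$, write $x=\theta+i\tau_0\tau$ and consider the neighbourhood
$$W=U\times\{|y|\leq r_0\},\qquad U=\{(\theta,\tau):\theta\in\R/2\pi\Z,\ |\tau|\leq5\}.$$
We take $W$ disjoint from the conic $Q=x_0^2+x_1^2+x_2^2=0$. Since $U\times\{0\}$ is symplectic, we can fix $\kappa\in(0,r_0)$ such that every smooth local graph $y=\varphi(x)$ with $|\varphi|\leq\kappa$ and $|d\varphi|\leq3\kappa$ is symplectic. Norms refer to the metric $d\theta^2+d\tau^2$. We call a graph \textit{flat} if $|\varphi|<\kappa$ and $|d\varphi|<\kappa$.

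\begin{set}\label{set: ring}
Let $S=\{s=0\}$ be a non-singular separating real algebraic curve of degree $n$, and let $S_+$ be one of its halves. Assume the following, for some $B$ and $W$ as above.
\begin{enumerate}
\item The intersection $S\cap W$ is a disjoint union of $q$ flat $\conj$-invariant graphs $\Sigma_1,\dots,\Sigma_q$ over $U$, called \textit{sheets}.
\item Set $e_i=1$ if $S_+\cap\Sigma_i$ is the part $\tau\geq0$ of $\Sigma_i$, and $e_i=-1$ if it is the part $\tau\leq0$. The signs $e_i$ are not all equal.
\end{enumerate}
The real parts $o_i$ of the sheets are nested ovals of $S$. Thanks to $(2)$, we can number them so that $o_1$ and $o_2$ are adjacent in the nest, $e_1=1$ and $e_2=-1$.
\end{set}

\begin{thm}\label{thm: main}
Assume Setup \ref{set: ring}, and let $p$ be a prime. There exist a non-singular separating real algebraic curve $C$ of degree $pn$ and separating real symplectic curves $C_1,C_2,\dots$ of degree $pn$, which coincide with $C$ near $\RP$, have the same complex orientations as $C$, and satisfy
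$$\lim_{j\to\infty}\mu_p(C_j)=\infty.$$
For $p=2$, one has $\mu_2(C_j)=8j-1$.
\end{thm}

For maximal curves, the role of the relation is played by torsion.

\begin{thm}\label{thm: max}
Assume Setup \ref{set: ring}. Suppose moreover that $S$ is maximal, $n$ is even and $q\geq3$. Then, for every odd $k\geq1$, there exists a maximal real symplectic curve $C^{(k)}$ of degree $2n$ such that $G(C^{(k)})$ has an element of order $k$. These curves coincide near $\RP$ and have the same complex orientations.
\end{thm}

The auxiliary curves are provided by the next statement, proved in Section \ref{subsec: exa}.

\begin{prop}\label{prop: ring}
For every $n\geq6$, there exists a maximal real algebraic curve of degree $n$ which satisfies Setup \ref{set: ring} with $q=\lfloor n/3\rfloor$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop: degree}]
The integers in $(1)$ are exactly the products $pn$ with $p$ prime and $n\geq6$. Apply Theorem \ref{thm: main} to the curve of Proposition \ref{prop: ring}, and extract a subsequence along which $\mu_p$ is strictly increasing.

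In $(2)$, the integer $n=m/2$ is even and at least $10$, so Theorem \ref{thm: max} applies to the curve of Proposition \ref{prop: ring}. The torsion subgroup of a finitely generated abelian group is finite. Hence the groups $G(C^{(k)})$ form infinitely many isomorphism classes.
\end{proof}

\section{Theorems \ref{thm: main} and \ref{thm: max} and applications}
In Section \ref{subsec: proof}, we prove the uniqueness of relations, describe the braiding and compute its effect on homology. The two theorems then follow from two choices of braids. Section \ref{subsec: exa} contains an example, the proof of Proposition \ref{prop: ring} and an application to involutions.

\subsection{Proof of Theorems \ref{thm: main} and \ref{thm: max}}\label{subsec: proof}
The first lemma is a variant of classical results from Smith theory \cite{Wil78, VZ93}. We include a proof.

\begin{lem}\label{lem: unique}
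Let $C$ be a separating real symplectic curve of degree $pn$.
\begin{enumerate}
\item If $p=2$, then $H_2(Y;\Z)$ has no $2$-torsion, and no non-empty proper union of connected components of $\widetilde R$ is zero in $H_2(Y;\Z/2)$.
\item For every $p$, any two relations are proportional.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p=2$. In the exact Smith sequence
$$H_1(\CP,C;\Z/2)\rightarrow H_1(Y;\Z/2)\rightarrow H_1(\CP;\Z/2),$$
both outer groups vanish, since $C$ is connected. So $H_1(Y;\Z/2)=0$ and, by duality, the torsion of $H_2(Y;\Z)$ has odd order.

Let $\sigma$ be the involution of $Y$ with fixed set $\widetilde R$. Suppose that a non-empty proper union $Z$ of components of $\widetilde R$ is null-homologous modulo $2$. Then $Y$ has a double covering branched along $Z$. It is unique because $H_1(Y;\Z/2)=0$, so $\sigma$ has a lift $\hat\sigma$, and $\hat\sigma^2$ is a deck transformation. On the normal planes of $Z$, the map $\hat\sigma$ is a rotation by $\pm\pi/2$, so $\hat\sigma^2$ is not the identity. But $\hat\sigma^2$ fixes both preimages of any point of $\widetilde R\setminus Z$. This contradiction proves $(1)$.

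The kernel $K$ of $H_2(\widetilde R;\Z)\rightarrow H_2(Y;\Q)$ is a primitive sublattice. Its elements map to odd torsion classes, hence to zero in $H_2(Y;\Z/2)$. By $(1)$, we have $\dim K/2K\leq1$. This proves $(2)$ for $p=2$.

Let $p$ be odd. Set $A=C\cup\RP$, $X=\CP\setminus A$ and $\widetilde X=\pi^{-1}(X)$. For a field $\mathbb K$, duality identifies $H^1(X;\mathbb K)$ with the kernel of $H_2(A;\mathbb K)\rightarrow H_2(\CP;\mathbb K)$. If $\mathbb K$ is $\Q$ or $\Z/p$, then $\RP$ is $\mathbb K$-acyclic. So $H_2(A;\mathbb K)\simeq H_2(C,\R C;\mathbb K)$, and this space has dimension $2$. Therefore
$$\dim H^1(X;\Z/p)\leq2\qquad\text{and}\qquad\dim H^1(X;\Q)\geq1.$$
Let $\Gamma=\pi_1(X)$ and $\Gamma'=\pi_1(\widetilde X)$. By Burnside's basis theorem, the finite $p$-group $\Gamma/(\Gamma')^p[\Gamma',\Gamma']$ is generated by two elements. It contains $H_1(\widetilde X;\Z/p)$ with index $p$, and Schreier's formula shows that this subgroup is generated by $p+1$ elements. Thus $\dim H^1(\widetilde X;\C)\leq p+1$.

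The $t$-invariant part of $H^1(\widetilde X;\C)$ is non-zero. The other $p-1$ eigenspaces are Galois conjugate, so they have a common dimension $d$. We get $(p-1)d\leq p$, that is, $d\leq1$. Finally, $H_2(\widetilde R;\C)$ injects into $H_2(\pi^{-1}(A);\C)$, and relations lie in the image of $H_3(Y,\pi^{-1}(A);\C)\simeq H^1(\widetilde X;\C)$. This proves $(2)$.
\end{proof}

From now on, assume Setup \ref{set: ring}. Write $\Sigma_i=\{y=\varphi_i(x)\}$. Fix a closed $\conj$-equivariant tubular neighbourhood $N\rightarrow S$ which is given over $\Sigma_i$ by the holomorphic map $(x,v)\mapsto(x,\varphi_i(x)+v)$. We take it so thin that $N\cap W$ is the part of $N$ over the sheets.

\begin{defn}\label{defn: satellite}
A \textit{$p$-fold satellite} of $S$ is a real symplectic curve $C\subset\Int N$ with the following properties, where at most one sheet, together with its oval, is declared \textit{exceptional}.
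\begin{enumerate}
\item One has $[C]=p[S]$ in $H_2(N;\Z)$.
\item Over every non-exceptional component of $\R S$, each fibre of $N$ meets $C$ transversally in $p$ points, all of them real.
\item Over every non-exceptional sheet, $C$ consists of $p$ disjoint flat $\conj$-invariant graphs. Over the part $|\tau|\geq1$ of the exceptional sheet, it consists locally of $p$ disjoint flat graphs.
\end{enumerate}
For a non-exceptional component $o$ of $\R S$, the \textit{band} $K_o\subset\RP$ is the union, over the points of $o$, of the smallest real segment of the fibre which contains the $p$ points of $C$.
\end{defn}

Let $C$ be such a satellite. Let $\Delta$ be the closed unit disc, with complex conjugation $c$. There is an equivariant identification $W\simeq U\times\Delta$, preserving the projection to $U$ and the orientation of the fibres, with two properties:
\begin{itemize}
\item the part of $N$ over $\Sigma_i$ is $U\times\Delta_i$, where the $\Delta_i$ are disjoint round discs centred on the real axis;
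\item if $\Sigma_i$ is not exceptional, then $C\cap(U\times\Delta_i)=U\times P_i$, where $P_i$ consists of $p$ real points.
\end{itemize}
Indeed, $U$ retracts equivariantly onto the circle $\tau=0$. Over this circle all the graphs involved are real and ordered, so they can be deformed linearly to constants. The equivariant isotopy extension theorem then gives the identification.

Let $P$ be the union of the $P_i$. Let $\Delta^\circ$ be $\Delta$ with the interior of the exceptional disc $\Delta_i$ removed, or $\Delta$ itself if no sheet is exceptional. Let $\beta$ be a product of Dehn twists, and their inverses, along circles in the interior of $\Delta^\circ\setminus P$. Set $\bar\beta=c\beta c$. Choose a smooth family $\psi_\tau$, $|\tau|\leq3$, of diffeomorphisms of $\Delta$ equal to the identity near $\partial\Delta$, such that
$$\psi_\tau=\mathrm{id}\ \text{ for }|\tau|\leq2,\qquad \psi_\tau=\beta^{-1}\ \text{ near }\tau=3,\qquad \psi_{-\tau}=c\,\psi_\tau\,c.$$
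It defines an equivariant diffeomorphism $\Psi(\theta,\tau,z)=(\theta,\tau,\psi_\tau(z))$ of $V=W\cap\{|\tau|\leq3\}$. Set
$$C'_\beta=(C\setminus V)\cup\Psi(C\cap V).$$
Since $\beta$ is the identity near $P$ and on the exceptional disc, $C'_\beta$ is a smooth $\conj$-invariant surface.

\begin{lem}\label{lem: symplectic}
The surface $C'_\beta$ is equivariantly isotopic to a real symplectic curve $C_\beta$ of degree $pn$ which coincides with $C$ near $\RP$. If $C$ is separating, then so is $C_\beta$, with the same complex orientations.
\end{lem}

\begin{proof}
Return to the coordinates $(x,y)$. For $0<\eta<1$, choose a smooth even function $\chi:[-5,5]\rightarrow[\eta,1]$ with $|\chi'|\leq2$, equal to $\eta$ for $2\leq|\tau|\leq3$, and to $1$ for $|\tau|\leq1$ and $|\tau|\geq4$. Let $C_\beta$ be obtained by applying $(x,y)\mapsto(x,\chi(\tau)y)$ to $C'_\beta\cap W$. Interpolating between $1$ and $\chi$ gives the isotopy.

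Over $2\leq|\tau|\leq3$, the surface $C_\beta$ is locally a union of graphs whose $C^1$-norm tends to $0$ with $\eta$. Over $1\leq|\tau|\leq2$ and $3\leq|\tau|\leq4$, it is locally a union of graphs of functions $\chi\varphi$, where the graph of $\varphi$ is flat. These satisfy $|\chi\varphi|\leq\kappa$ and $|d(\chi\varphi)|\leq3\kappa$. Elsewhere $C_\beta=C$. So $C_\beta$ is symplectic for small $\eta$.

The construction gives an equivariant diffeomorphism $C\rightarrow C_\beta$, which is the identity near $\RP$ and is homotopic in $\CP$ to the inclusion. The other assertions follow.
\end{proof}

We can therefore compute the invariants of $C_\beta$ in the covering $\pi:Y\rightarrow\CP$ branched along $C'_\beta$. Let $F\rightarrow\Delta^\circ$ be the cyclic covering of degree $p$ with monodromy $t$ around every point of $P$, and with trivial monodromy around the exceptional disc. It is trivial over $\Delta\setminus\bigcup_i\Int\Delta_i$. Fix one copy $F_0\subset F$ of this set, and let $\gamma_i\subset F_0$ be the lift of $\partial\Delta_i$, oriented counterclockwise. The maps $\beta$ and $\bar\beta$ have unique lifts to $F$ which are the identity over $\partial\Delta$. We denote their actions on $H_1(F;\Z)$ by $\beta_*$ and $\bar\beta_*$.

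The next lemma is the main step. The boundary of $N$, restricted to a half of $S$, lifts to a $3$-chain of $Y$. Near the ovals $o_1$ and $o_2$, this chain reaches $\RP$ from opposite sides, so it passes through both the braid and its mirror image.

\begin{lem}\label{lem: key}
There exist a $t$-equivariant homomorphism $\Theta:H_1(F;\Z)\rightarrow H_2(Y;\Z)$ and integral $2$-cycles $\rho_o$ of $\pi^{-1}(K_o)$, one for each non-exceptional component $o$ of $\R S$, such that
\begin{equation}\label{eq: key}
\sum_{o\notin\{o_1,\dots,o_q\}}[\rho_o]+\Theta\Big(\sum_{e_i=1}\beta_*\gamma_i-\sum_{e_i=-1}\bar\beta_*\gamma_i\Big)=0\quad\text{in }H_2(Y;\Z).
\end{equation}
Moreover, the following hold.
\begin{enumerate}
\item If $\Sigma_i$ is not exceptional, then $\Theta(\gamma_i)=[\rho_{o_i}]$ and $\rho_{o_i}=S^1\times\gamma_i'$, where $\gamma'_i$ is a $1$-cycle homologous to $\gamma_i$ in $F$ and independent of $\beta$.
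\item If $p=2$, then $T_o=\pi^{-1}(K_o)$ is a torus and $\rho_o=\pm T_o$. In this case, $\Theta(t\gamma_i)=-\Theta(\gamma_i)$ for every $i$.
\end{enumerate}
\end{lem}

\begin{proof}
The surfaces $C'_\beta$ and $C$ are homotopic in $N\cup V$, so $[C'_\beta]=p[S]$ in $H_2(N\cup V;\Z)$. Hence the linking number with $C'_\beta$ of any loop outside $N\cup V$ is divisible by $p$. It follows that $\pi$ is trivial over the closure $E$ of $\CP\setminus(N\cup V)$. Fix a section of $\pi$ over $E$.

Set $V^\circ=S^1\times[-3,3]\times\Delta^\circ$. Pulled back to $V^\circ$ by $\Psi$, the covering $\pi$ is branched along $S^1\times[-3,3]\times P$. Its monodromy is trivial on $S^1\times[-3,3]\times\partial\Delta\subset E$ and around the exceptional disc. So $\Psi$ lifts to a $t$-equivariant identification
\begin{equation}\label{eq: product}
S^1\times[-3,3]\times F\simeq\pi^{-1}(\Psi(V^\circ)).
\end{equation}
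We choose it so that, over $\partial\Delta$, the copy $F_0$ corresponds to the fixed section. Set $\Theta(\gamma)=[S^1\times\{\tau\}\times\gamma]$. This class does not depend on $\tau$.

Let $S^\circ$ be obtained from $S_+$ by removing the parts $|\tau|<3$ of the sheets. The restriction of the circle bundle $\partial N\rightarrow S$ to $S^\circ$ is an oriented $3$-manifold contained in $E$. Let $M\subset Y$ be its image under the section. Its boundary has one torus for each component of $\R S$.

Let $o\notin\{o_1,\dots,o_q\}$. The corresponding torus lies in $\pi^{-1}(N|_o)$, which deformation retracts onto $\pi^{-1}(K_o)$. We define $\rho_o$ as the image of the torus under this retraction.

If $e_i=1$, the torus corresponding to $o_i$ lies over $S^1\times\{3\}\times\partial\Delta_i$, with $S^1$ oriented by increasing $\theta$. On the face $\tau=3$, the map $\Psi^{-1}$ is $\beta$. The set $\Delta\setminus\bigcup_i\Int\Delta_i$ is connected, so \eqref{eq: product} identifies the section over it with the image of $F_0$ under the lift of $\beta$. The class of the torus is therefore $\Theta(\beta_*\gamma_i)$. If $e_i=-1$, the torus lies over $\tau=-3$, with $S^1$ oriented by decreasing $\theta$, and its class is $-\Theta(\bar\beta_*\gamma_i)$. Now \eqref{eq: key} is the equality $[\partial M]=0$.

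For $(1)$, retract $\Delta_i$ onto the real segment spanned by $P_i$. This deforms $\gamma_i$ to a cycle $\gamma_i'$ lying over the segment, and we set $\rho_{o_i}=S^1\times\{0\}\times\gamma_i'$.

For $(2)$, the space $\pi^{-1}(N|_o)$ is an oriented annulus bundle over a circle with two boundary components, and $T_o$ is its core. So $T_o$ is a torus, homologous up to sign to each boundary component. Finally, the part of $Y$ over $S^1\times\{3\}\times\Delta_i$ is an oriented $3$-manifold. For an exceptional $\Sigma_i$, its boundary represents $\pm\Theta(\gamma_i+t\gamma_i)$. For the other sheets, $\gamma_i+t\gamma_i$ already bounds in $F$.
\end{proof}

We need one standard formula. Let $\lambda\subset\Delta^\circ\setminus P$ be a circle with trivial monodromy, and let $a\subset F$ be one of its lifts. The Dehn twist $D_\lambda$ lifts to the product of the twists along the disjoint circles $t^ra$. For a suitable convention on the direction of the twists,
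\begin{equation}\label{eq: twist}
(D_\lambda)_*\gamma=\gamma+\sum_{r=0}^{p-1}(\gamma\cdot t^ra)\,t^ra\qquad\text{for all }\gamma\in H_1(F;\Z).
\end{equation}
Note also that $\gamma_1+\dots+\gamma_q$ is homologous to a boundary component of $F$, so it has zero intersection with every class.

\begin{proof}[Proof of Theorem \ref{thm: main}]
For small $\delta>0$, consider the real curve of degree $pn$ given by
$$s^{\,p-2\lfloor p/2\rfloor}\prod_{r=1}^{\lfloor p/2\rfloor}\big(s^2-r\delta^2Q^n\big)=0.$$
It lies in $\Int N$. Over a neighbourhood of $\R S\cup\Sigma_1\cup\dots\cup\Sigma_q$, where $Q$ does not vanish, it consists of $p$ disjoint local sections of $N$, which tend to the zero section in the $C^1$ topology as $\delta\to0$. They are real over $\R S$, because $Q>0$ there. Let $C$ be a sufficiently small non-singular real perturbation of this curve. Then $C$ is an algebraic $p$-fold satellite with no exceptional sheet.

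The preimage of $\R S$ under the projection $C\rightarrow S$ is $\R C$, so $C$ is separating. If $p=2$, the union of the bands is bounded by $\R C$, and it is orientable exactly when $n$ is even. So it equals $R$. For every $p$, the $\rho_o$ are thus cycles of $\widetilde R$.

The discs $\Delta_1$ and $\Delta_2$ are adjacent. Let $\lambda$ be a round circle, centred on the real axis, which encloses $p-1$ points of $P_1$, one point of $P_2$ and no other point of $P$. It is disjoint from $\Delta_i$ for $i>2$. Let $a$ be a lift of $\lambda$. For $j\geq1$, set
$$\beta=D_{\partial\Delta_1}^{\,j}\circ D_\lambda\qquad\text{and}\qquad C_j=C_\beta.$$
Both circles are $c$-invariant and $c$ reverses the orientation. So $\bar\beta$ is isotopic to $D_{\partial\Delta_1}^{-j}\circ D_\lambda^{-1}$ relative to $P\cup\partial\Delta$.

For the rest of the proof, we replace every class by its projection to the $\zeta$-eigenspace of $t$, keeping the same notation. For integral classes $\gamma$ and $\gamma'$, set
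$$\langle\gamma,\gamma'\rangle=\sum_{r=0}^{p-1}(\gamma\cdot t^r\gamma')\,\zeta^r.$$
This defines a skew-Hermitian form on the eigenspace, and \eqref{eq: twist} becomes $(D_\lambda)_*\gamma=\gamma+\langle\gamma,a\rangle a$. The same formula holds for $D_{\partial\Delta_1}$, with $\gamma_1$ in place of $a$.

The circles $\lambda$ and $\partial\Delta_1$ cross at two points, with opposite signs. The intersection of the discs they bound contains $p-1$ points of $P$. So, over the two crossings, $\gamma_1$ meets two lifts of $\lambda$ which differ by $t^{\pm1}$. Setting $u=\langle\gamma_1,a\rangle$, we get
$$|u|=|1-\zeta|\neq0,\qquad\langle a,\gamma_1\rangle=-\bar u,\qquad\langle\gamma_2,a\rangle=-u.$$
Moreover, $\langle\gamma_i,a\rangle=0$ for $i>2$, and $\langle\gamma_i,\gamma_1\rangle=0$ for all $i$. Hence $\beta_*$ and $\bar\beta_*$ fix $\gamma_i$ for $i>2$, and
$$\beta_*\gamma_1=\gamma_1+ua-j|u|^2\gamma_1,\qquad\bar\beta_*\gamma_2=\gamma_2+ua+j|u|^2\gamma_1.$$
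The terms $ua$ cancel in \eqref{eq: key}. By $(1)$ of Lemma \ref{lem: key}, the cycle
\begin{equation}\label{eq: relation}
v_j=(1-2j|u|^2)\,\rho_{o_1}-\rho_{o_2}+\sum_{i>2}e_i\rho_{o_i}+\sum_{o\notin\{o_1,\dots,o_q\}}\rho_o
\end{equation}
maps to zero in $H_2(Y;\C)$.

Since $u\neq0$, the projections of $\gamma_1$ and $\gamma_2$ are non-zero, and so are those of $\rho_{o_1}$ and $\rho_{o_2}$. The bands are disjoint, so $v_j$ is a relation. For $i=1,2$, let $m_i$ be the absolute value of a non-zero multiplicity of $\rho_{o_i}$. These numbers do not depend on $j$, and
$$\mu_p(C_j)\geq\big|1-2j|u|^2\big|\,\frac{m_1}{m_2}\longrightarrow\infty.$$
If $p=2$, then $t$ reverses the orientation of each $T_o$, so the projection leaves $\rho_o=\pm T_o$ unchanged. As $|u|^2=4$, we obtain $\mu_2(C_j)=8j-1$. The remaining assertions follow from Lemma \ref{lem: symplectic}.
\end{proof}

For Theorem \ref{thm: max}, the satellite is obtained by Wiman's doubling \cite{Wim23}, in the symplectic form used by Orevkov \cite{Ore12}. All its branch points lie on one oval of $S$, and the braid drags the two strands over this oval around two other strands.

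\begin{proof}[Proof of Theorem \ref{thm: max}]
Let $\mathcal N$ be the normal bundle of $S$, and let $Z$ be a set of $2n^2$ points of $o_3$. The real line bundles $\mathcal N^{\otimes2}$ and $\mathcal O_S(Z)$ have the same degree, and their real parts are orientable over every component of $\R S$. These data classify real line bundles up to smooth equivariant isomorphism \cite{BHH10}. So $\mathcal N^{\otimes2}$ has a smooth equivariant section $h$ which vanishes only on $Z$, and which is a non-vanishing multiple of $x-x_*$ near each $x_*\in Z$.

The sign of $h$ on a component $o$ of $\R S$ can be changed at will. Indeed, take a real function $f$ on $S_+$ equal to $1$ near $o$ and to $0$ outside a collar of $o$, extend $e^{i\pi f}$ equivariantly to $S$, and multiply $h$ by it. We may therefore assume that $h$ is the square of a non-zero real vector at every point of $\R S\setminus o_3$. After a further multiplication by a non-vanishing equivariant function, we may also assume that $h=\pm(x-x_*)$ near each $x_*\in Z$. For small $\delta>0$, set
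$$C=\{v\in N:\ v^2=\delta^2h\}.$$
This is a smooth connected $\conj$-invariant surface. It is holomorphic over a fixed neighbourhood of $Z$, and elsewhere it consists of two local sections which are $C^1$-close to $S$. So it is a $2$-fold satellite with exceptional sheet $\Sigma_3$.

As $n$ is even, all components of $\R S$ are ovals. Each of the $\frac{(n-1)(n-2)}2$ ovals other than $o_3$ gives two ovals of $C$. Each of the $n^2$ arcs of $o_3$ on which $h\geq0$ gives one. The total is
$$(n-1)(n-2)+n^2=\frac{(2n-1)(2n-2)}2+1,$$
so $C$ is maximal, and so is every $C_\beta$. The surface $R$ consists of the annuli $K_o$, $o\neq o_3$, and of $n^2$ discs. Hence $\widetilde R$ consists of the tori $T_o$ and of $n^2$ spheres. By $(1)$ of Lemma \ref{lem: unique}, the classes $[T_o]$ are independent modulo $2$. Since $H_2(Y;\Z)$ has no $2$-torsion, they are also independent over $\Z$.

Let $\lambda$ be as in the previous proof, enclosing one point of $P_1$ and one point of $P_2$. Let $\lambda'\subset\Delta^\circ\setminus P$ be an embedded circle which encloses $\lambda$ and $\Delta_3$, and no further point of $P$. The covering $F$ is trivial over the pair of pants bounded by $\lambda'$, $\lambda$ and $\partial\Delta_3$. So these circles, oriented counterclockwise, have lifts $a'$, $a$ and $\gamma_3$ with $a'=a+\gamma_3$ in $H_1(F;\Z)$. We also have $ta=-a$, and the boundary classes $\gamma_3$ and $t\gamma_3$ have zero intersection with every class. Set $\xi=\gamma_3-t\gamma_3$. Formula \eqref{eq: twist} gives
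$$(D_\lambda)_*\gamma=\gamma+2(\gamma\cdot a)\,a,\qquad(D_{\lambda'})_*\gamma=\gamma+(\gamma\cdot a)(2a+\xi).$$
For $j\in\Z$, the map $\beta=(D_{\lambda'}D_\lambda^{-1})^j$ therefore acts by
$$\beta_*\gamma=\gamma+j(\gamma\cdot a)\,\xi.$$
As before, $\epsilon=\gamma_1\cdot a$ equals $\pm1$, while $\gamma_2\cdot a=-\epsilon$ and $\gamma_i\cdot a=0$ for $i>2$.

Let $\tilde c$ be the lift of $c$ to $F$ which preserves $F_0$. It changes the sign of every $\gamma_i$ and of $\xi$, and $\bar\beta_*=\tilde c_*\beta_*\tilde c_*$. Hence $\bar\beta_*\gamma_i=\beta_*\gamma_i$ for every $i$. The argument of $\Theta$ in \eqref{eq: key} is thus $\sum_ie_i\gamma_i+2\epsilon j\,\xi$. By $(2)$ of Lemma \ref{lem: key}, we have $\Theta(\xi)=2\Theta(\gamma_3)$, and \eqref{eq: key} becomes
\begin{equation}\label{eq: torsion}
(e_3+4\epsilon j)\,\Theta(\gamma_3)=\sum_{o\neq o_3}\pm[T_o].
\end{equation}

Given an odd $k\geq1$, choose $j$ with $|e_3+4\epsilon j|=k$, and set $C^{(k)}=C_\beta$. By \eqref{eq: torsion}, the order of $\Theta(\gamma_3)$ in $G(C^{(k)})$ divides $k$. Conversely, suppose that $l\,\Theta(\gamma_3)=\sum_on_o[T_o]$ with $l,n_o\in\Z$. Multiplying by $k$ and using the independence of the tori, we get $l=\pm kn_o$. So the order is exactly $k$. The remaining assertions follow from Lemma \ref{lem: symplectic}.
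\end{proof}

\subsection{Examples and applications}\label{subsec: exa}

\begin{exa}\label{exa: twelve}
Take $n=6$ and $p=2$. The sextic $S$ of Proposition \ref{prop: ring} has eleven ovals, two of which are close to $O$. The curve $C$ is a small non-singular perturbation of $s^2=\delta^2Q^6$, and $\R C$ bounds eleven thin annuli. All the curves $C_j$ have degree $12$ and this same real part. The eleven tori over the annuli satisfy exactly one linear relation in the double plane. By \eqref{eq: relation}, it reads
$$(8j-1)[T_1]+[T_2]+\dots+[T_{11}]=0$$
for suitable orientations. So no two of the curves $C_1,C_2,\dots$ are topologically equivalent.
\end{exa}

We now prove Proposition \ref{prop: ring}. We follow the classical method of Harnack, Hilbert and Brusotti, with the cubic $B$ as auxiliary curve; see \cite{Vir90} for an account. The signs $e_i$ are controlled by the following result.

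\begin{thm}[{\cite[Section 2]{Fie81}}]\label{thm: fiedler}
Consider two non-singular separating real algebraic plane curves, each with a fixed complex orientation, whose intersection points are all real and transverse. If a small non-singular perturbation of their union smooths every node in accordance with these orientations, then it is separating, and the orientation inherited by its real part is a complex orientation.
\end{thm}

\begin{proof}[Proof of Proposition \ref{prop: ring}]
Let $I$ be an arc of $J$. We say that a non-singular real curve of degree $d$ \textit{winds along} $I$ if its real part contains an arc which is a graph over $I$, in a tubular neighbourhood of $J$, and which crosses $I$ transversally at $3d$ points. By B\'ezout's theorem, such a curve has no other common point with $B$.

Let $I_1$ and $I_2$ be small disjoint arcs of $J$ around two of its three inflection points. By perturbing the inflectional tangents, we find any prescribed number of real lines which wind along $I_1$, or along $I_2$, and which meet $B$ at pairwise distinct points.

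There is also a conic which winds along an arc. Take a real inflection point as the origin of the group law, and let $w$ be the point of order $2$ on $J$. Since $6w=0$, some real conic meets $B$ only at $w$. It is non-singular, because $w$ is not an inflection point. So it contains a graph over a small arc $I_0$ around $w$, disjoint from $I_1$ and $I_2$. Six distinct points of $J$ which are close enough to $w$ and have sum zero lie on a nearby real conic, and this conic winds along $I_0$.

Write $n=3q+d_0$ with $d_0\in\{0,1,2\}$. We perform $q$ steps, each of which raises the degree by $3$. All the lines and the conic used below can be chosen in advance. They do not meet $O$, so we can take $W$ disjoint from them.

\textbf{Base case}: If $d_0=1$, start with a line winding along $I_1$. If $d_0=2$, start with the conic above. These curves are maximal and do not meet $W$. If $d_0=0$, the first step produces the cubic $b+\varepsilon\ell_1\ell_2\ell_3=0$, where the lines $\ell_i=0$ wind along $I_1$ and $\varepsilon$ is small. This cubic is maximal, winds along $I_1$ and has one sheet.

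\textbf{Induction step}: Let $S=\{s=0\}$ be a maximal curve of degree $d\geq1$ which winds along one of the three arcs, say $I$, and which satisfies $(1)$ of Setup \ref{set: ring}. Choose $I'\in\{I_1,I_2\}$ different from $I$. Let $f$ be a product of $d+3$ real linear forms whose lines meet $B$ at $3(d+3)$ distinct points of $I'$. For small $\varepsilon\neq0$, the curve
$$S'=\{sb+\varepsilon f=0\}$$
is non-singular and winds along $I'$. The sheets of $S$ and $U\times\{0\}$ are pairwise disjoint flat graphs. Hence $S'\cap W$ consists of flat $\conj$-invariant graphs close to them, and $S'$ has one more sheet than $S$.

Fix a complex orientation of $S$, and give $B$ the complex orientation for which $I$ and the arc of $\R S$ over $I$ run in opposite directions. These two arcs bound a chain of $3d-1$ digons. The form $sb$ has the same sign in all the corners of these digons, and $f$ has constant sign on $I$. So, for one sign of $\varepsilon$, all $3d$ nodes are smoothed in accordance with the orientations. We choose this sign. Then each digon gives one component of $\R S'$, and the two complementary arcs give one more. Counting also the other components of $\R S$ and the oval near $O$, we find
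$$3d+\frac{(d-1)(d-2)}2+1=\frac{(d+2)(d+1)}2+1$$
components. So $S'$ is maximal.

It remains to compare the signs. By Theorem \ref{thm: fiedler}, the inherited orientation of $\R S'$ is a complex orientation, and we keep it for the next step. The old sheets thus keep their signs. The new oval near $O$ and the arc of $\R S'$ over $I'$ both carry the orientation given to $B$; this is also true for the first step when $d_0=0$. At the next step, $B$ must therefore be given the opposite orientation. So sheets created at consecutive steps have opposite signs. Since $q\geq2$, condition $(2)$ of Setup \ref{set: ring} holds.
\end{proof}

In the lowest degrees, the theorem of Siebert and Tian shows that our curves differ only by their position with respect to the real structure.

\begin{cor}\label{cor: involutions}
Let $A\subset\CP$ be a non-singular complex algebraic curve of degree $12$, $14$ or $16$. There are infinitely many anti-symplectic involutions of $\CP$ which preserve $A$, no two of which are conjugate by a homeomorphism preserving $A$.
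\end{cor}

\begin{proof}
By \cite{ST05}, every smooth symplectic surface of degree at most $17$ in $\CP$ is symplectically isotopic to an algebraic curve, and isotopies of symplectic surfaces are induced by Hamiltonian isotopies of $\CP$. Non-singular complex curves of a given degree form a connected family. So, for the curves $C_j$ of Theorem \ref{thm: main} with $p=2$ and $n=6,7$ or $8$, there are symplectomorphisms $\phi_j$ with $\phi_j(C_j)=A$. The involutions $\phi_j\circ\conj\circ\phi_j^{-1}$ preserve $A$. A homeomorphism which preserves $A$ and conjugates two of them matches their fixed sets. It thus gives a topological equivalence between two of the curves $C_j$, which is impossible since $\mu_2(C_j)=8j-1$.
\end{proof}

\begin{rem}
The invariant $\mu_p$ is used here for satellites of curves of degree at least $6$. Our method therefore does not decide finiteness in prime degrees, in degrees below $12$, or in degrees $15$ and $25$.
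\end{rem}

\end{document}
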